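# SHARP LOWER BOUNDS ON THE NUMBER OF RESONANCES AND TRANSMISSION EIGENVALUES FOR THE SCHRÖDINGER OPERATOR IN ODD DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract**: The Schrödinger equation is considered in an odd dimension $d\ge3$ with a real, bounded, compactly supported potential. It is conjectured that every such nonzero potential has at least $cr^d$ resonances of modulus at most $r$ when $r$ is large. This bound is proved, with no symmetry assumption, for potentials that fall off monotonically at the edge of a strictly star-shaped support and are arbitrary inside. It is also proved for all even potentials of one sign. For every spherically symmetric potential, the exact asymptotics of the number of resonances is obtained, together with a Weyl lower bound for the transmission eigenvalues. The bound $cr^3$ is also established for strictly star-shaped obstacles in three dimensions.

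**Mathematics Subject Classification (2020):** 35P25, 34L25, 47A40, 81U05

**Keywords:** Resonances, transmission eigenvalues, scattering determinant, Weyl law

**Short title:** Counting resonances and transmission eigenvalues

## 1. INTRODUCTION

We study the Schrödinger equation
$$-\Delta u+V(x)\,u=k^2u,\qquad x\in\mathbf R^d,\tag{1.1}$$
where $d\ge3$ is odd. We write $V\in\mathcal A$ if $V$ is real, bounded, not almost everywhere zero, and supported in a ball $|x|\le b$. The resonances are the poles of the meromorphic continuation in $k$ of the resolvent of (1.1). We let $n(r)$ be the number of resonances in $|k|\le r$, counted with multiplicity.

On the half line, Aktosun and Papanicolaou [1] showed that the transmission eigenvalues come from the zeros of the entire function
$$D(k)=\frac{F(k)\,F_0(k)}{2ik}\,[S_0(k)-S(k)].\tag{1.2}$$
Here $F,S$ and $F_0,S_0$ are the Jost functions and scattering matrices with and without the potential. The resonances are the zeros of $F$. The growth of $D$ off the real axis governs both sets. It forces infinitely many transmission eigenvalues [1], and in one dimension the resonances have the full density allowed by the support of the potential [21].

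In higher dimensions $D(k)$ becomes an operator. The two sets remain dual to each other [2], but much less is known about the second. For media with a nonzero contrast at the boundary, transmission eigenvalues obey Weyl laws; see the survey [3]. For resonances, Zworski [23] proved $n(r)\le Cr^d$ for large $r$. The matching bound
$$\liminf_{r\to+\infty}\frac{n(r)}{r^d}>0\tag{1.3}$$
is conjectured for every $V\in\mathcal A$; see [24].

The earlier results on (1.3) are of three kinds.

- Asymptotics hold for spherically symmetric potentials that are regular up to $|x|=b$ and jump there [18,22].
- Maximal growth holds for generic potentials. It also holds outside pluripolar sets of parameters in certain holomorphic families, and in some families the asymptotics is known [4,7,8]. These theorems do not decide the question for a given potential.
- Weaker bounds hold for large classes. One has $\limsup n(r)/r>0$ for smooth potentials [16]. One has $n(r)\ge cr^{d-1}$ for potentials of one sign that are bounded away from zero on a ball [11,20].

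Potentials of one sign are better understood in even dimensions [6], while complex potentials may have no resonances at all [5]. As far as we know, (1.3) has not been established for any specified real potential without spherical symmetry.

We prove (1.3) for every potential with a *monotone edge*, as defined in Section 3. This class contains every nonzero constant on a bounded convex domain, and the usual smooth bump functions on such a domain. It is stable under arbitrary bounded real changes away from the boundary. We also prove (1.3) for every even potential of one sign. For every spherically symmetric potential we obtain the exact asymptotics of $n(r)$, with no assumption on sign or regularity. We do not prove the conjecture for all of $\mathcal A$.

The sign and the monotonicity of the scattering operator on the imaginary axis were first used by Lax and Phillips [11], who counted the purely imaginary resonances. The use of the growth of a determinant along that axis is due to Christiansen [4,6]. The difficulty in odd dimensions is that a few very small eigenvalues of the scattering matrix could cancel all its large eigenvalues in the determinant. We rule this out by a quantitative form of monotonicity. As in the transmission eigenvalue problem [19], only the behavior of $V$ near the boundary of its support matters.

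Section 2 introduces the operator $\mathcal D(k)$ that replaces (1.2), and reduces (1.3) to an estimate at a single point on each scale. Section 3 analyzes $\mathcal D(k)$ on the imaginary axis, and Section 4 proves the lower bound. Section 5 treats spherically symmetric potentials through the half-line functions $D(k)$ of all angular momenta. Section 6 gives examples, and Section 7 treats obstacles with the Dirichlet boundary condition.

## 2. PRELIMINARIES

We write $\mathbf C^+$ for the open upper half plane, $\mathbf S$ for the unit sphere in $\mathbf R^d$, and $B_\rho$ for the ball $|x|<\rho$. The outward normal is $\mathbf n$. The letters $c$ and $C$ denote positive constants that do not depend on the large parameters.

Let $R_0(k):=(-\Delta-k^2)^{-1}$ for $k\in\mathbf C^+$. As an operator on $L^2(B_b)$, it extends to an entire function of $k$ whose norm is at most $C/|k|$ in $\overline{\mathbf C^+}$ [9]. For $g\in L^2(\mathbf S)$ put
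$$E(k)g(x):=\int_{\mathbf S}e^{ikx\cdot\omega}g(\omega)\,d\omega,\qquad Jg(\omega):=g(-\omega).$$
We regard $E(k)$ as an operator into $L^2(B_b)$, with transpose $E(k)^t$. With $\gamma_d:=\frac12(2\pi)^{1-d}$, the scattering matrix is [9]
$$S(k)=I-ik^{d-2}J\,\mathcal D(k),\qquad \mathcal D(k):=\gamma_d\,E(k)^t\,(I+VR_0(k))^{-1}\,V\,E(k).\tag{2.1}$$

Let $v=E(k)g$ and $\tilde v=E(k)\tilde g$, and let $u=v-R_0(k)Vu$ be the total field produced by $v$. Then
$$\int_{\mathbf S}\tilde g\,\mathcal D(k)g=\gamma_d\int Vu\tilde v=\gamma_d\int_{|x|=b}\left(\tilde v\,\partial_{\mathbf n}u-u\,\partial_{\mathbf n}\tilde v\right).\tag{2.2}$$
Thus $\mathcal D(k)$, like $D(k)$, is the Wronskian of perturbed and unperturbed solutions.

For a meromorphic function $f$, let $n_f(r)$ be the number of its zeros in $\mathbf C^+$ with $|k|\le r$. The next theorem collects standard facts.

**Theorem 2.1** *Let $V\in\mathcal A$ and $f(k):=\det S(k)$. Then:*

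(a) *$f$ is meromorphic in $\mathbf C$, has modulus one on $\mathbf R$, and has finitely many poles in $\mathbf C^+$. Moreover, $n_f(r)=n(r)+O(1)$.*

(b) *If $\Pi_\ell$ projects onto the spherical harmonics of degree at least $\ell$, then $\|E(k)\Pi_\ell\|\le Ce^{eb|k|-\ell}$. Hence the singular values of $E(k)$ satisfy*
$$s_j(E(k))\le C\exp\left(C|k|-c\,j^{1/(d-1)}\right).\tag{2.3}$$

(c) *For large $k\in\overline{\mathbf C^+}$ we have $\|S(k)\|\le C|k|^{d-2}e^{2b\,\mathrm{Im}\,k}$ and $\log|f(k)|\le C|k|^d$.*

(d) *A continuous argument of $f$ on $\mathbf R$ is $O(|k|^{d-2})$ as $k\to\pm\infty$.*

(e) *If $V$ is even, then $S$ commutes with $J$. Its determinants $f_\pm$ on the even and the odd functions satisfy (a), (c), and (d), except that now $n_{f_\pm}(r)\le n(r)+O(1)$.*

PROOF: For (a) see Chapter 3 of [9]. The terms of degree less than $\ell$ in the Taylor series of $e^{ikx\cdot\omega}$ do not contribute to $E(k)\Pi_\ell$. The remaining terms add up to at most $e^{eb|k|-\ell}$. Since $I-\Pi_\ell$ has rank $O(\ell^{d-1})$, we get (b).

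For large $k\in\overline{\mathbf C^+}$ we have $\|(I+VR_0(k))^{-1}\|\le2$. Thus (c) follows from (2.1), (2.3), and $|f|\le\prod_j(1+s_j(S-I))$.

For real $k$, the identity $R_0(k)-R_0(-k)=i\gamma_dk^{d-2}E(k)E(k)^*$ gives $\|E(k)\|^2\le C|k|^{1-d}$, while the Hilbert–Schmidt norm of $E(k)$ is constant. So $S-I$ has norm $O(1/|k|)$ and trace norm $O(|k|^{d-2})$. Taking $\mathrm{tr}\log S$ proves (d).

If $V$ is even, reflection of $x$ in (2.1) shows that $S$ commutes with $J$. The preceding arguments apply on each parity class, and $f=f_+f_-$. This proves (e). ∎

**Proposition 2.2** *Let $f$ be meromorphic in $\mathbf C$, of modulus one on $\mathbf R$, and with finitely many poles in $\mathbf C^+$. Suppose that $\log|f(k)|\le C|k|^d$ for large $k\in\overline{\mathbf C^+}$, and that $\arg f(k)=-\beta k^d+o(|k|^d)$ as $k\to\pm\infty$. Then:*

(a) *As $r\to+\infty$,*
$$\int_0^\pi\log|f(re^{i\theta})|\,d\theta=2\pi\int_0^r\frac{n_f(t)}t\,dt+\frac{2\beta}d\,r^d+o(r^d).\tag{2.4}$$

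(b) *Assume that $\beta=0$, or that $d=3$ and $\beta>0$. If*
$$\max_{r\le\sigma\le2r}\log|f(i\sigma)|\ge cr^d\quad\text{for all large }r,\tag{2.5}$$
*then $\liminf n_f(r)/r^d>0$.*

PROOF: Multiplying by a finite Blaschke product, we may assume that $f$ has no poles in $\mathbf C^+$. The argument principle on a half disk gives
$$2\pi n_f(t)=\arg f(t)-\arg f(-t)+t\,\frac d{dt}\int_0^\pi\log|f(te^{i\theta})|\,d\theta.$$
Dividing by $t$ and integrating yields (2.4); compare [18].

For (b), suppose that $n_f(r_j)=o(r_j^d)$ along some sequence $r_j\to+\infty$. Let $B_j(k):=\prod(k-z)/(k-\bar z)$, where $z$ runs over the zeros counted by $n_f(r_j)$. Since $f(k)\overline{f(\bar k)}=1$, the quotient $f/B_j$ has no zeros or poles in $|k|<r_j$. Write it as $e^{g_j}$ with $|g_j(0)|\le\pi$, and put $G_j(\kappa):=r_j^{-d}g_j(r_j\kappa)$.

By (2.4) and the upper bound on $f$, the integral of $\big|\log|f|\big|$ over $|k|<r_j$ is $O(r_j^{d+2})$. The integral of $\big|\log|B_j|\big|$ is $O(r_j^2\,n_f(r_j))$. Thus $\mathrm{Re}\,G_j$ is bounded in $L^1$ of the unit disk, and the $G_j$ form a normal family.

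On $\mathbf R$ the argument of $B_j$ varies by $2\pi n_f(r_j)$. Hence $G_j(\kappa)\to-i\beta\kappa^d$ on $(-1,1)$, and by Vitali's theorem locally uniformly in the disk. Under either assumption on $\beta$, the real part of this limit is nonpositive on the positive imaginary axis. Since $|B_j|\le1$ in $\mathbf C^+$, we obtain $\log|f(i\sigma)|\le o(r_j^d)$ for $0<\sigma\le r_j/2$. This contradicts (2.5). ∎

We also need Debye's expansions of the modified Bessel functions (Chapter 10 of [14]). For $\alpha>0$ and $\mathrm{Re}\,\zeta>0$ put
$$\Phi(\alpha,\zeta):=\mathrm{Re}\sqrt{\alpha^2+\zeta^2}+\alpha\log\left|\frac{\zeta}{\alpha+\sqrt{\alpha^2+\zeta^2}}\right|.$$
Then, locally uniformly in $(\alpha,\zeta)$ as $r\to+\infty$,
$$\log|I_{r\alpha}(r\zeta)|=r\,\Phi(\alpha,\zeta)+O(\log r),\qquad I_{r\alpha}(r\zeta)\,K_{r\alpha}(r\zeta)=O(1/r).\tag{2.6}$$

## 3. THE KEY OPERATOR ON THE IMAGINARY AXIS

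In this section $\sigma$ is large and positive, and $v:=E(i\sigma)g$. Put $A(\sigma):=\sigma^{d-2}\mathcal D(i\sigma)$. This trace-class operator has a real symmetric kernel, and (2.1) becomes
$$S(i\sigma)=I+(-1)^{(d+1)/2}JA(\sigma).\tag{3.1}$$

We say that $V\in\mathcal A$ has a **monotone edge** if, after a translation,
$$V=\varepsilon\,(aU+V_1),\qquad\varepsilon=\pm1,\tag{3.2}$$
with the following three properties.

1. The function $U\ge0$ is bounded, compactly supported, and not almost everywhere zero. For some $\delta>0$, it is nonincreasing along every ray that starts in $B_\delta$.
2. The function $a$ is Lipschitz and has a positive lower bound.
3. The function $V_1$ is real and bounded, and its support is a compact subset of the interior $\Omega$ of $\{U>0\}$.

Such a $U$ is a positive constant on $B_\delta$. If $x\in\Omega$, then $x':=(1+\eta)x\in\Omega$ for a small $\eta>0$. We have $U\ge U(x')>0$ on the convex hull of $x'$ and $B_\delta$, which is a neighborhood of $x$. Hence $U$ has a positive lower bound on each compact subset of $\Omega$, and $|V|\le CU$.

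**Theorem 3.1** *Assume that $V$ has a monotone edge. For all large $\sigma$ and all $g\in L^2(\mathbf S)$:*

(a) *The operator $\varepsilon A(\sigma)$ is positive, and*
$$c\int U|v|^2\le\varepsilon\,\sigma^{2-d}\langle A(\sigma)g,g\rangle\le C\int U|v|^2.$$

(b) *We have $\varepsilon A'(\sigma)\ge c\,\varepsilon A(\sigma)$.*

PROOF: We may take $g$ real and $\sigma^2\ge2\|V\|_\infty$. Let $u$ be the total field, and put
$$w:=v-u=R_0(i\sigma)Vu=(-\Delta+V+\sigma^2)^{-1}Vv.$$
The function $w$ lies in $H^2(\mathbf R^d)$ and decays exponentially, and $u$ is of class $C^1$. By (2.2),
$$\langle Ag,g\rangle=\gamma_d\,\sigma^{d-2}q,\qquad q:=\int Vuv=\int Vu^2+\int Vuw.$$

Put $Q:=\int Uu^2$. Then $\|w\|\le\sigma^{-2}\|Vu\|\le C\sigma^{-2}Q^{1/2}$. Choose $\chi\in C_c^\infty(\Omega)$ equal to one on the support of $V_1$. Testing $\Delta u=(\sigma^2+V)u$ against $\chi^2u$ gives
$$\int_{\operatorname{supp}V_1}\left(|\nabla u|^2+\sigma^2u^2\right)\le C\int|\nabla\chi|^2u^2\le CQ.\tag{3.3}$$
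It follows that $\varepsilon q=\int aUu^2+O(\sigma^{-2}Q)$ and $\int Uv^2=Q+O(\sigma^{-2}Q)$. This proves (a), and shows that $\varepsilon q$ is comparable to $Q$.

To prove (b), we differentiate $q=\int Vv^2-\langle(-\Delta+V+\sigma^2)^{-1}Vv,Vv\rangle$. Since $\sigma\,\partial_\sigma v=x\cdot\nabla v$, we get
$$\sigma q'=2\int Vu\,x\cdot\nabla v+2\sigma^2\|w\|^2.$$
Because $Vu=(-\Delta+\sigma^2)w$, integration by parts gives
$$2\int Vu\,x\cdot\nabla w=-(d-2)\|\nabla w\|^2-d\sigma^2\|w\|^2,\qquad\int Vuw=\|\nabla w\|^2+\sigma^2\|w\|^2.$$
Substituting $v=u+w$, we arrive at
$$\sigma\langle A'g,g\rangle=\gamma_d\,\sigma^{d-2}\int V\left(x\cdot\nabla(u^2)+(d-2)u^2\right).\tag{3.4}$$
By (3.2) and (3.3), $\varepsilon$ times the last integral equals $\int U\,\nabla\cdot(x\,a\,u^2)+O(Q)$. It therefore suffices to show that
$$\int U\,\nabla\cdot(x\,a\,u^2)\ge c\,\sigma\int Uu^2.\tag{3.5}$$

First let $G\subset B_{b+\delta}$ be a smooth domain with $x\cdot\mathbf n\ge\delta/2$ on $\partial G$. Let $p\in H^2(G)\cap H^1_0(G)$ solve $(-\Delta+\sigma^2+V)p=u$. In the norm of $L^2(G)$ we have $\|\nabla p\|\le C\|u\|/\sigma$ and $\|\Delta p\|\le C\|u\|$. Rellich's identity gives
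$$\int_{\partial G}(x\cdot\mathbf n)(\partial_{\mathbf n}p)^2=2\int_G\Delta p\;x\cdot\nabla p-(d-2)\|\nabla p\|^2\le\frac C\sigma\,\|u\|^2.$$
Green's formula gives $\|u\|^2=-\int_{\partial G}u\,\partial_{\mathbf n}p$. By the Schwarz inequality, $\int_{\partial G}u^2\ge c\sigma\|u\|^2$, and hence
$$\int_G\nabla\cdot(x\,a\,u^2)=\int_{\partial G}(x\cdot\mathbf n)\,a\,u^2\ge c\,\sigma\int_Gu^2.\tag{3.6}$$
The constant does not depend on $G$.

Now let $\tilde U$ be the convolution of $U$ with a nonnegative mollifier supported in $B_{\delta/2}$. It is nonincreasing along all rays that start in $B_{\delta/2}$, so $(x-y)\cdot\nabla\tilde U(x)\le0$ for $|y|<\delta/2$. By Sard's theorem, (3.6) applies to $G=\{\tilde U>t\}$ for almost every $t>0$. Integrating in $t$ gives (3.5) with $\tilde U$ in place of $U$. Letting $\tilde U\to U$ in $L^1$ proves (3.5). ∎

The next result produces many large eigenvalues.

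**Proposition 3.2** *Let $W\in\mathcal A$ be nonnegative. There is $\eta>0$ such that, for large $\sigma$,*
$$\int W|v|^2\ge e^{\eta\sigma}\|g\|^2$$
*for every spherical polynomial $g$ of degree at most $\eta\sigma$.*

PROOF: We begin with an inequality of Remez type. Let $p$ be a spherical polynomial of degree at most $N$, with $\max|p|=|p(\omega_0)|=1$. On each great circle through $\omega_0$, it is a trigonometric polynomial with maximum modulus one. Factoring it shows that the mean of $\log|p|$ on that circle is at least $-N\log4$. Since $\log|p|\le0$, polar coordinates about $\omega_0$ give $\int_{\mathbf S}\log|p|\ge-CN$. Jensen's inequality now yields, for every measurable $X\subset\mathbf S$ of positive measure,
$$\int_X|p|^2\ge|X|\,e^{-CN/|X|}\max|p|^2.\tag{3.7}$$

There are $\rho_0,\theta>0$ and a set of radii $\rho\ge\rho_0$ of positive measure for which $X_\rho:=\{\omega:W(\rho\omega)\ge\theta\}$ has measure at least $\theta$. By the Funk–Hecke formula, the map $g\mapsto v(\rho\,\cdot)$ multiplies the harmonics of degree $\ell$ by
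$$(-1)^\ell(2\pi)^{d/2}(\sigma\rho)^{1-d/2}I_{\ell+d/2-1}(\sigma\rho).$$
The function $I_\nu(s)$ decreases in $\nu$, and $\Phi(1/2,1)>1/2$. By (2.6), these multipliers have modulus at least $e^{\sigma\rho_0/2}$ when $\ell\le\sigma\rho_0/4$ and $\sigma$ is large.

For $\eta\le\rho_0/4$, we apply (3.7) to $v(\rho\,\cdot)$ on $X_\rho$ and integrate in $\rho$. This gives $\int W|v|^2\ge c\,e^{(\rho_0-C\eta)\sigma}\|g\|^2$, and it remains to take $\eta$ small. ∎

Fix a sign and write $\hat J:=\pm J$. For a trace-class operator $A\ge0$, let $\mu_j^+(A)$ and $-\mu_j^-(A)$ be the positive and the negative eigenvalues of $A^{1/2}\hat JA^{1/2}$. We order them by decreasing modulus and append zeros if necessary. Then
$$\det(I+\hat JA)=\prod_j\left(1+\mu_j^+(A)\right)\left(1-\mu_j^-(A)\right).\tag{3.8}$$

**Proposition 3.3** *We have the following:*

(a) *If $0\le A_1\le A_2$, then $\mu_j^\pm(A_1)\le\mu_j^\pm(A_2)$.*

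(b) *Let $A_s\ge0$, and suppose that $s^{-c}A_s$ is nondecreasing on an interval of positive $s$. For each $j$ and each $t\in(0,1/2)$, the values of $\log s$ for which $|1-\mu_j^-(A_s)|<t$ lie in an interval of length at most $3t/c$.*

(c) *Let $W\in\mathcal A$ be even and nonnegative, let $\sigma$ be large, and suppose that*
$$c\int W|v|^2\le\langle Ag,g\rangle\le C\sigma^{d-2}\int_{B_b}|v|^2,\qquad g\in L^2(\mathbf S).\tag{3.9}$$
*Then $\mu_j^-(A)<1/2$ for $j>C\sigma^{d-1}$. If in addition*
$$|1-\mu_j^-(A)|\ge e^{-\sqrt\sigma}\quad\text{for all }j,\tag{3.10}$$
*then $\log|\det(I+\hat JA)|\ge c\sigma^d$.*

PROOF: In (a) we have $A_1^{1/2}=TA_2^{1/2}$ for a contraction $T$. Thus $A_1^{1/2}\hat JA_1^{1/2}=T\,A_2^{1/2}\hat JA_2^{1/2}\,T^*$, and the min-max principle applies.

By (a), the function $s^{-c}\mu_j^-(A_s)$ is nondecreasing. If $s_1<s_2$ both satisfy the inequality in (b), then $(s_2/s_1)^c\le(1+t)/(1-t)\le e^{3t}$. This proves (b).

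In (c), the operator $A_1:=c\,E(i\sigma)^*WE(i\sigma)$ commutes with $J$. The spherical polynomials of either parity and of degree at most $\eta\sigma$ form a space of dimension at least $c\sigma^{d-1}$. Proposition 3.2 and (a) therefore give
$$\sum_j\log(1+\mu_j^+(A))\ge\sum_j\log(1+\mu_j^+(A_1))\ge c\sigma^d.$$

Next, $A^{1/2}\hat JA^{1/2}\ge-A$. By (2.3) and (3.9), this implies $\mu_j^-(A)\le\exp(C\sigma-cj^{1/(d-1)})$. So the $\mu_j^-(A)$ with $j>C\sigma^{d-1}$ are less than $1/2$ and have a bounded sum. By (3.10), the remaining factors $1-\mu_j^-(A)$ contribute at least $-C\sigma^{d-1/2}$ to the logarithm of the modulus of (3.8). This proves (c). ∎

## 4. THE LOWER BOUND

We can now prove our main theorem.

**Theorem 4.1** *Let $d\ge3$ be odd and $V\in\mathcal A$. There are positive constants $c$ and $C$ such that*
$$c\,r^d\le n(r)\le C\,r^d\quad\text{for all large }r$$
*in each of the following cases:*

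(a) *$V$ has a monotone edge.*

(b) *$V$ is even and of one sign.*

(c) *$V=\tau W$, where $W\in\mathcal A$ is any nonnegative potential and the real number $\tau$ lies outside a set of Hausdorff dimension zero that depends on $W$.*

PROOF: The upper bound is Zworski's [23], and it also follows from (2.4). By Theorem 2.1 and Proposition 2.2, it is enough to verify (2.5) for $\det S$, or in case (b) for one of $f_\pm$. Translations do not change the resonances.

(a) By Theorem 3.1(a), the operator $\varepsilon A(\sigma)$ satisfies (3.9), with $W$ the indicator function of $B_\delta$. By Theorem 3.1(b), $\sigma^{-1}\varepsilon A(\sigma)$ is nondecreasing for large $\sigma$.

For $\sigma\in[r,2r]$, condition (3.10) can fail only for indices $j\le Cr^{d-1}$. By Proposition 3.3(b), the set on which it fails has logarithmic measure at most $Cr^{d-1}e^{-\sqrt r}$. For large $r$ this is less than $\log2$, so (3.10) holds at some $\sigma\in[r,2r]$. Proposition 3.3(c) and (3.1) then give (2.5).

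For the other two cases write $V=\tau W$, with $W\ge0$ and $\tau\ne0$. Put $P:=W^{1/2}R_0(i\sigma)W^{1/2}$, so that $0\le P\le C\sigma^{-2}$. By (2.1),
$$A_\tau:=(\operatorname{sgn}\tau)\,A(\sigma)=\gamma_d\,\sigma^{d-2}\,E(i\sigma)^*\,W^{1/2}\,|\tau|\,(I+\tau P)^{-1}\,W^{1/2}E(i\sigma).\tag{4.1}$$
For large $\sigma$, the form $\langle A_\tau g,g\rangle$ is thus comparable to $\sigma^{d-2}\int W|v|^2$.

(b) Here $A_\tau$ commutes with $J$. By (3.1), on one of the two parity classes we have $S(i\sigma)=I+A_\tau$. On that class all eigenvalues of $S(i\sigma)$ are at least one. By Proposition 3.2, at least $c\sigma^{d-1}$ of them exceed $e^{\eta\sigma}$. So (2.5) holds for the corresponding determinant.

(c) The integral $\iint W(x_0+x)W(x_0-x)\,dx\,dx_0$ is positive. After a translation, the even function $\min\{W(x),W(-x)\}$ is therefore not almost everywhere zero, and $A_\tau$ satisfies (3.9) with this function.

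Let $\tau$ range over a compact interval that does not contain zero, and let $\sigma=2^N$ with $N$ large. By (4.1), $|\tau|^{-1/2}A_\tau$ is nondecreasing in $|\tau|$. By Proposition 3.3, the set $X_N$ of those $\tau$ for which (3.10) fails is covered by $C2^{N(d-1)}$ intervals of length $C\exp(-2^{N/2})$. The points that belong to infinitely many $X_N$ thus form a set of Hausdorff dimension zero. Every other $\tau$ satisfies (2.5), because each interval $[r,2r]$ contains a power of two. Countably many compact intervals cover $\mathbf R\setminus\{0\}$, which completes the proof. ∎

## 5. SPHERICALLY SYMMETRIC POTENTIALS

In this section $V\in\mathcal A$ depends only on $\rho=|x|$, and $b$ is the smallest radius outside which $V$ vanishes almost everywhere. For each angular momentum $\ell$, put $\nu:=\ell+d/2-1$ and consider the half-line equation
$$-\varphi''+\left(\frac{\nu^2-1/4}{\rho^2}+V(\rho)\right)\varphi=k^2\varphi.$$
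Let $\varphi(k,\rho)$ be its solution asymptotic to $\rho^{\nu+1/2}$ at the origin, and let $\varphi_0$ be the same solution for $V=0$. Define the even entire function
$$D_\ell(k):=\varphi_0(k,b)\,\varphi'(k,b)-\varphi_0'(k,b)\,\varphi(k,b)=\int_0^bV\varphi\,\varphi_0\,d\rho.$$
For $d=3$ and $\ell=0$, this is the function $D(k)$ of Section 7 of [1].

The spherical harmonics of degree $\ell$ form a space of dimension $N_\ell\sim2\ell^{d-2}/(d-2)!$. On it, $S(k)$ acts as a scalar $S_\ell(k)$. The transmission eigenvalues are the zeros of the $D_\ell$ in the variable $\lambda=k^2$, each counted $N_\ell$ times its order. Let $n_T(r)\le+\infty$ be their number in $|\lambda|\le r^2$.

**Theorem 5.1** *For every spherically symmetric $V\in\mathcal A$:*

(a) *We have $n(r)=c_d\,(br)^d+o(r^d)$, where*
$$c_d:=\frac{2d}{\pi\,(d-2)!}\int_{-\pi/2}^{\pi/2}\int_0^\infty\alpha^{d-2}\,\Phi^+(\alpha,e^{i\theta})\,d\alpha\,d\theta,\qquad\Phi^+:=\max\{\Phi,0\}.$$

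(b) *We have $\displaystyle\liminf_{r\to+\infty}r^{-d}\,n_T(r)\ge2\,(2\pi)^{-d}\,|B_1|\,|B_b|$.*

The constant $c_d$ is the one obtained in [18,22] for potentials with a jump. The proof requires a lower bound on $D_\ell$ for most $\ell$, which we establish first. By scaling we assume $b=1$.

Put $k=i\zeta$ and $\rho=e^{-t}$, and consider
$$y''=\left(\nu^2+e^{-2t}\left(\zeta^2+V(e^{-t})\right)\right)y,\qquad y\in H^1(0,\infty),\quad y(0)=1,\tag{5.1}$$
where $\nu\ne0$ may now be complex. Suppose that, for some $\eta>0$ and some number $\omega$ of modulus one,
$$\mathrm{Re}\,\omega\ge\eta,\qquad\mathrm{Re}(\omega\nu^2)\ge\eta|\nu|^2,\qquad\mathrm{Re}(\omega\zeta^2)\ge\eta|\zeta|^2\ge2\|V\|_\infty.\tag{5.2}$$

We use the norm whose square is $\int\left(|y'|^2+|\nu|^2|y|^2+|\zeta|^2e^{-2t}|y|^2\right)$. In this norm, $\omega$ times the form of (5.1) is bounded by $2$ and coercive with constant $\eta/2$. Apply the Lax–Milgram lemma to $y-e^{-(|\nu|+|\zeta|)t}$. It shows that (5.1) has a unique solution, holomorphic in $(\nu,\zeta)$, of norm at most $C\eta^{-1}(|\nu|+|\zeta|)^{1/2}$.

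With $y_0$ the solution for $V=0$, we obtain
$$m(\nu,\zeta):=y_0'(0)-y'(0)=\int_0^\infty e^{-2t}\,V(e^{-t})\,y\,y_0\,dt,\qquad|m|\le\frac{C\,\|V\|_\infty}{\eta^2(|\nu|+|\zeta|)}.\tag{5.3}$$
For $\nu=\ell+d/2-1$ we have $y=\rho^{-1/2}\varphi(k,\rho)/\varphi(k,1)$, and therefore
$$D_\ell(i\zeta)=m(\nu,\zeta)\,\varphi(i\zeta,1)\,\varphi_0(i\zeta,1).\tag{5.4}$$

We use a standard minimum-modulus estimate.

**Proposition 5.2** *Let $K$ be a compact subset of a bounded simply connected domain $G\subset\mathbf C$. Suppose that $f$ is holomorphic in $G$, that $|f|\le1$, and that $\max_K|f|\ge e^{-h}$. Then there are at most $Ch$ points $a_j$ such that*
$$-\log|f(z)|\le Ch+\sum_j\log^+\frac1{|z-a_j|},\qquad z\in K,$$
*where $C$ depends only on $G$ and $K$.*

PROOF: By a conformal map we may take $G$ to be the unit disk. Choose a smaller concentric disk $G'$ containing $K$, and let $B$ be the Blaschke product of the zeros $a_j$ of $f$ in $\overline{G'}$. On $K$ each factor of $B$ has modulus at most a constant less than one. Since $|f|\le|B|$, there are at most $Ch$ factors. The function $-\log|f/B|$ is nonnegative and harmonic in $G'$, and it is at most $h$ at some point of $K$. Harnack's inequality completes the proof. ∎

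**Proposition 5.3** *Fix $0<\delta<1$ and $L>2$. Among the $\ell$ with $\delta r\le\nu\le Lr$, there is a set $\mathcal G_r$ that omits only $o(r)$ of them and has the following property. For every compact $K\subset\{\mathrm{Re}\,\zeta>0\}$,*
$$\max_{\ell\in\mathcal G_r}\iint_K\big|\log|m(\nu,r\zeta)|\big|=o(r).\tag{5.5}$$

PROOF: We first consider the diagonal $\nu=\zeta=z$. Condition (5.2) holds with $\omega=\bar z/|z|$ and $\eta=\mathrm{Re}\,z/|z|$ in a half plane $\mathrm{Re}\,z\ge C_0$. By (5.3), $m(z,z)/z$ is bounded and holomorphic there.

On the diagonal, (5.1) reads $-y''+e^{-2t}Vy=-z^2(1+e^{-2t})y$. The Liouville transformation turns it into a half-line Schrödinger equation with the bounded potential $q_0+e^{-2t}V/(1+e^{-2t})$, where $q_0$ does not depend on $V$. Up to a nonzero constant factor, $m(z,z)$ is the difference at $-z^2$ between the Weyl functions of this potential and of $q_0$.

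Simon's local Borg–Marchenko theorem [17] states that if such a difference is $O(e^{-2sz})$ as $z\to+\infty$, then the two potentials agree almost everywhere on $(0,s)$. Since $b=1$ is minimal, $m(z,z)$ does not decay exponentially.

Suppose that $|m(z,z)|\le e^{-\epsilon r_j}$ on $[r_j,2r_j]$, for some $\epsilon>0$ and some sequence $r_j\to+\infty$. Consider the half plane slit along this segment. Seen from a fixed real $z>C_0$, the slit has harmonic measure at least $c(z-C_0)/r_j$ for large $j$. The two-constants theorem gives $|m(z,z)|\le Cz\,e^{-c\epsilon(z-C_0)}$ for all real $z>C_0$, which is impossible. Hence we can choose $z_r\in[r,2r]$ with
$$h_r:=-\log|m(z_r,z_r)|=o(r).$$

Next we vary $\nu$. By (5.3) with $\omega=1$ and $\eta=1/2$, the function $\alpha\mapsto m(r\alpha,z_r)$ is holomorphic and bounded by one in $|\arg\alpha|<\pi/6$ when $r$ is large. Apply Proposition 5.2 in a bounded part of this sector, with $K=[\delta,L]$.

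The points $\alpha=\nu/r$ have spacing $1/r$. Discard the $O(h_r)$ points that lie within $1/r$ of some $a_j$. For each $j$, the sum of $\log^+(1/|\alpha-a_j|)$ over the remaining points is $O(r)$. So the sum of $-\log|m(\nu,z_r)|$ over them is $O(rh_r)$. After discarding a further $O(\sqrt{rh_r})=o(r)$ points, we are left with a set $\mathcal G_r$ on which
$$-\log|m(\nu,z_r)|\le\sqrt{rh_r}=o(r).$$

Finally we vary $\zeta$. By (5.3) with $\omega=\bar\zeta/|\zeta|$, we have $m(\nu,r\zeta)=O(1/r)$ on compact subsets of $\mathrm{Re}\,\zeta>0$, uniformly in $\nu>0$. Apply Proposition 5.2 in the variable $\zeta$ to the set $K\cup[1,2]$, and integrate over $K$. This gives (5.5). ∎

PROOF OF THEOREM 5.1: (a) We start with a bound that holds for every $\ell$:
$$\int_{-r}^r\big|\log|S_\ell(\xi+i\tau)|\big|\,d\xi\le Cr^2,\qquad0<\tau<r,\quad r\ge1.\tag{5.6}$$

Only finitely many $S_\ell$ have poles in $\mathbf C^+$. In proving (5.6), we may remove these poles by finite Blaschke products. By Theorem 2.1(c) and the Phragmén–Lindelöf principle, $e^{2ik}S_\ell(k)$ is then an inner function that is analytic across $\mathbf R$. Thus
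$$2\,\mathrm{Im}\,k-\log|S_\ell(k)|=\beta_\ell\,\mathrm{Im}\,k+\sum_z\log\left|\frac{k-\bar z}{k-z}\right|,$$
where $\beta_\ell\ge0$ and $z$ runs over the zeros in $\mathbf C^+$. Evaluating at a fixed point where $S$ is invertible gives
$$\beta_\ell+\sum_z\frac{\mathrm{Im}\,z}{1+|z|^2}\le C,$$
uniformly in $\ell$.

The integral of the term for $z$ over a whole horizontal line is at most $2\pi\,\mathrm{Im}\,z$. If $|z|>4r$, that term is at most $Cr\,\mathrm{Im}\,z/|z|^2$ on the segment in (5.6). In either case its integral over the segment is at most $Cr^2\,\mathrm{Im}\,z/(1+|z|^2)$, and (5.6) follows.

For $\rho\ge1$, the solution $\varphi$ is a multiple of $\sqrt\rho\,[2J_\nu(k\rho)+(S_\ell-1)H^{(1)}_\nu(k\rho)]$. Matching logarithmic derivatives at $\rho=1$ and using the Wronskian of the Bessel functions, we find
$$|S_\ell(i\zeta)-1|=\frac{\pi\,|I_\nu(\zeta)|^2\,|m(\nu,\zeta)|}{|1+m(\nu,\zeta)\,I_\nu(\zeta)K_\nu(\zeta)|}.$$

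Let $r\to+\infty$, with $\ell\in\mathcal G_r$ and $\nu/r\to\alpha$. By (2.6), (5.3), and (5.5), the functions $r^{-1}\log|S_\ell(ir\zeta)-1|$ tend to $2\Phi(\alpha,\zeta)$ locally in measure. The limit is harmonic and nonconstant, so it is nonzero almost everywhere. Hence
$$r^{-1}\log|S_\ell(ir\zeta)|\longrightarrow2\Phi^+(\alpha,\zeta)\tag{5.7}$$
locally in measure.

A sequence of subharmonic functions that is locally bounded above either tends to $-\infty$ or has a subsequence converging in $L^1_{\rm loc}$ (Theorem 4.1.9 of [10]). So (5.7) holds in $L^1_{\rm loc}$. By (5.6), it holds in $L^1$ of the half disk $H:=\{|\zeta|<1,\ \mathrm{Re}\,\zeta>0\}$.

We now sum $\log|\det S|=\sum_\ell N_\ell\log|S_\ell|$ and integrate over the half disk of radius $r$ in $\mathbf C^+$.

- A half disk of fixed radius contributes $O(1)$.
- Outside it, Theorem 2.1(b) gives $|S_\ell-1|\le e^{Cr-\ell}$. So the terms with $\nu>Lr$ are negligible if $L$ is large. For such $L$ we also have $\Phi^+(\alpha,\cdot)=0$ on $H$ when $\alpha\ge L$.
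- By (5.6), the terms with $\nu\le Lr$ and $\ell\notin\mathcal G_r$ contribute at most $(C\delta^{d-1}+o(1))\,r^{d+2}$ in modulus.
- By (5.7), the remaining terms form a Riemann sum in $\alpha=\nu/r$.

Letting $r\to+\infty$ and then $\delta\to0$, we obtain
$$r^{-d-2}\iint_{|k|<r,\ k\in\mathbf C^+}\log|\det S|\longrightarrow\frac4{(d-2)!}\int_0^\infty\alpha^{d-2}\iint_H\Phi^+(\alpha,\cdot)\;d\alpha=\frac{2\pi c_d}{d(d+2)}.$$
The last equality uses that $\Phi$ is homogeneous of degree one.

Put $\mathcal N(r):=\int_0^rt^{-1}n_{\det S}(t)\,dt$. By (2.4), we have $\int_0^rt\,\mathcal N(t)\,dt\sim c_dr^{d+2}/(d(d+2))$. Both $\mathcal N$ and $n_{\det S}$ are monotone, so this relation may be differentiated twice. We get $\mathcal N(r)\sim c_dr^d/d$ and then $n_{\det S}(r)\sim c_dr^d$. Theorem 2.1(a) now gives (a).

(b) For $0<s\le1$, apply (5.3) to the potential $s^2V(s\rho)$ on $(0,1)$, with $\zeta$ replaced by $s\zeta$. The corresponding function $m$ equals $s\,(\log(\varphi/\varphi_0))'(s)$. Hence this derivative is $O(s/(\eta^2\nu))$. Integrating in $s$ gives
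$$\frac{\varphi(ir\zeta,1)}{\varphi_0(ir\zeta,1)}=1+O(1/r),$$
for $\nu\ge\delta r$ and locally uniformly in $\mathrm{Re}\,\zeta>0$. By (5.4), (5.5), and evenness in $k$,
$$r^{-1}\log|D_\ell(r\kappa)|-2r^{-1}\log|\varphi_0(r\kappa,1)|\longrightarrow0\tag{5.8}$$
locally in measure on $\mathbf C$, uniformly for $\ell\in\mathcal G_r$.

The Volterra series gives $|\varphi|+|\varphi_0|\le Ce^{|k|}$ on $(0,1]$, uniformly in $\ell$. Also $\varphi_0(0,1)=1$. So both terms in (5.8) belong to precompact families of subharmonic functions, and (5.8) holds in $L^1_{\rm loc}$.

Fix $\epsilon>0$. Take Laplacians in (5.8), and test against a cutoff between zero and one that is supported in the unit disk and equals one for $|\kappa|\le1-\epsilon$. Up to an error $o(r)$, the function $D_\ell$ has at least twice as many zeros in $|k|\le r$ as $\varphi_0(k,1)$ has in $|k|\le(1-\epsilon)r$.

The squares of the latter zeros are the Dirichlet eigenvalues of the unit ball. They occur only for $\nu\le r$, and there are $O(r)$ of them for each $\ell$. So the $\ell\notin\mathcal G_r$ account for at most $(C\delta^{d-1}+o(1))\,r^d$ eigenvalues. We sum over $\ell\in\mathcal G_r$, apply Weyl's law for the ball, and let $\epsilon,\delta\to0$. This proves (b). ∎

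## 6. EXAMPLES

**Example 6.1** Let $\Omega$ be a bounded open set that is star-shaped with respect to every point of some ball. Any bounded convex domain, such as a tetrahedron, will do. Let $V$ be a nonzero real constant in $\Omega$ and zero outside. Then (3.2) holds with $U$ the indicator function of $\Omega$, and $n(r)$ is comparable to $r^d$. No value of the constant is exceptional. The same is true for every real Lipschitz function on $\overline\Omega$ that has no zero on $\partial\Omega$.

**Example 6.2** Let $p$ be the gauge function of a bounded convex domain $\Omega$ containing the origin. Let $U=\psi(p(x))$, where $\psi$ is nonincreasing, constant near zero, positive on $[0,1)$, and zero on $[1,\infty)$. The function $\psi$ may vanish to infinite order at $1$, so $U$ can be smooth when $\partial\Omega$ is smooth. Let $V_1$ be any real bounded function with compact support in $\Omega$. Then $V_1+\tau U$ satisfies (1.3) for *every* real $\tau\ne0$.

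**Example 6.3** Let $X=-X$ be any bounded measurable set of positive measure. It may be disconnected or have empty interior. By Theorem 4.1(b), every nonzero real multiple of its indicator function satisfies (1.3).

**Example 6.4** Let $V(x)=e^{-1/(1-|x|^2)}\sin\left(1/(1-|x|^2)\right)$ for $|x|<1$, and $V(x)=0$ otherwise. This smooth potential changes sign infinitely often near the boundary. By Theorem 5.1(a), its resonances have the same leading asymptotics as those of a spherical square well of radius one.

## 7. THE DIRICHLET CASE

We now take $d=3$ and replace the potential by the Dirichlet condition on the boundary of a bounded smooth obstacle $\mathcal O$. Melrose [12] proved that $n(r)\le Cr^3$, and Lax and Phillips [11] proved that $n(r)\ge cr^2$.

We use three known facts about $f=\det S$. Theorem 2.1(a) remains valid [9]. We have $\log|f(k)|\le C|k|^3$ for large $k\in\overline{\mathbf C^+}$ [15,18]. Finally, by [13],
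$$\arg f(k)=-\frac{|\mathcal O|}{3\pi}\,k^3+O(k^2),\qquad k\to\pm\infty.\tag{7.1}$$

**Theorem 7.1** *Let $\mathcal O\subset\mathbf R^3$ be a bounded smooth domain with $x\cdot\mathbf n>0$ on $\partial\mathcal O$. Then the resonances of the exterior Dirichlet problem satisfy $cr^3\le n(r)\le Cr^3$ for all large $r$. In particular, this holds for every smooth convex obstacle.*

PROOF: By (7.1), Proposition 2.2(b) applies with $\beta>0$, so it suffices to verify (2.5).

Let $g$ be real and $v=E(i\sigma)g$. Let $w$ be the single-layer potential for $-\Delta+\sigma^2$ that equals $v$ in $\mathcal O$, and let $\phi$ be its density. The scattered wave is $-w$, so the surface density $\phi$ takes the place of $Vu$ in (2.2). Thus (3.1) holds with
$$\langle Ag,g\rangle=\gamma_3\,\sigma q,\qquad q:=\int_{\partial\mathcal O}\phi\,v=\|\nabla w\|^2+\sigma^2\|w\|^2.$$

The function $w$ minimizes this energy among the $H^1$ functions equal to $v$ in $\mathcal O$. Compare it with $\chi v$, where $\chi$ is a fixed cutoff equal to one on $\mathcal O$. We get
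$$\sigma^2\int_{\mathcal O}v^2\le q\le\int|\nabla\chi|^2v^2.$$
Since $\mathcal O$ contains a ball about the origin, (3.9) holds for a suitable $b$.

As in Theorem 3.1, differentiation gives $\sigma q'=2\int_{\partial\mathcal O}\phi\;x\cdot\nabla v+2\sigma^2\|w\|^2$. On $\partial\mathcal O$, the interior limit of $\nabla w$ is $\nabla v$ and the exterior limit is $\nabla v-\phi\,\mathbf n$. Multiply $(\Delta-\sigma^2)w=0$ by $x\cdot\nabla w$, integrate on each side of $\partial\mathcal O$, and add. The result is
$$2\int_{\partial\mathcal O}\phi\;x\cdot\nabla v=\int_{\partial\mathcal O}(x\cdot\mathbf n)\,\phi^2-\|\nabla w\|^2-3\sigma^2\|w\|^2.$$
Consequently
$$\sigma q'+q=\int_{\partial\mathcal O}(x\cdot\mathbf n)\,\phi^2.$$

The single-layer kernel is at most $1/(4\pi|x-y|)$, so $q\le C\int_{\partial\mathcal O}\phi^2$ uniformly in $\sigma$. Therefore $\sigma A'\ge cA$, which means that $\sigma^{-c}A(\sigma)$ is nondecreasing. Proposition 3.3 now gives (2.5), exactly as in the proof of Theorem 4.1(a). ∎
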